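\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{maintheorem}{Main Theorem}
\renewcommand{\themaintheorem}{\Roman{maintheorem}}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\setlist[enumerate]{label=\textit{\roman*.)},itemsep=1pt}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\dd}{\mathrm d}

\title{Quantization of Integrable Systems via\\ Generically Adapted Formalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every holomorphic integrable system with compact fibres on a K\"ahler symplectic manifold has a deformation quantization in which the Hamiltonians still commute. The same holds on Poisson manifolds with trivial canonical bundle, and in the algebraic category. Nothing is assumed about the singular fibres. The proof uses a formality that is adapted to the Hamiltonians near a single regular fibre.
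\end{abstract}

\tableofcontents

\section{Introduction}

This paper shows that algebraically completely integrable systems remain integrable after deformation quantization. By Kontsevich's formality theorem \cite{K1}, every Poisson bracket is the first order commutator of a star product. Much less is known about quantizing a bracket together with a family of functions.

The best known instance is an old open question. Let $H_1,\dots,H_m$ be the commuting Hamiltonians of an integrable system. Are there a quantization and corrections $\hat H_i=H_i+O(\hbar)$ with $[\hat H_i,\hat H_j]=0$? Garay and van Straten \cite{GvS} identified the obstructions, which they call anomalies, and showed that they vanish under a torsion-freeness assumption. Sharygin and Talalaev \cite{ST} studied the obstructions on Poisson manifolds. Lagrangian fibrations without singular fibres are treated in \cite{Ar,BrD,RY}, so the difficulty lies in the singular fibres. To our knowledge, the positive results that allow complicated singular fibres concern particular systems. The deepest is the quantization of the Hitchin system by Beilinson and Drinfeld \cite{BD}, which rests on affine Lie algebras at the critical level. The corresponding higher cohomology was studied by Frenkel and Teleman \cite{FT}.

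Recently, Esposito, Nest, Schnitzer and Tsygan \cite{ENST} quantized momentum maps on Poisson manifolds. Their idea is to use a formality that is \emph{adapted} to the action, meaning that its higher Taylor coefficients vanish on the generators. Such a formality is compatible with curvature, and carries a classical momentum map to a quantum one. An integrable system is the momentum map of an abelian Lie algebra. However, the hypothesis of \cite{ENST} implies that the action preserves a connection, and the flows of an integrable system in general do not.

Our strategy is to work first near one regular fibre, where a weight count gives a similar vanishing as far as the Hamiltonians and the curvature are concerned. We also call this property adaptedness.

\begin{maintheorem}\label{mt1}
Near a regular fibre of a compact integrable system, Kontsevich's formality has a globalization that is adapted to the Hamiltonians. Its curvature vanishes, and the Hamiltonians commute without any correction.
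\end{maintheorem}

Compact integrable systems are defined in Definition~\ref{def:cis}. As a second step we show that every global obstruction vanishes near that fibre. By theorems of Koll\'ar and Takegoshi the obstructions are sections of torsion-free sheaves, so they vanish everywhere.

\begin{maintheorem}\label{mt2}
Let $f\colon X\to B$ be a compact integrable system. Assume that $X$ is K\"ahler and that its canonical bundle is pulled back from $B$. The latter is automatic if $X$ is symplectic. Then $X$ has a quantization $\cA$ with the following properties.
\begin{enumerate}
\item Every Hamiltonian lifts to $\cA(X)$, and $\cA(X)$ is commutative.
\item The algebra $H^\bullet(X,\cA)$ is graded commutative and has no $\hbar$-torsion, and its reduction modulo $\hbar$ is $H^\bullet(X,\cO_X)$.
\end{enumerate}
If the system is algebraic, $\cA$ can be chosen algebraic.
\end{maintheorem}

The theorem applies to every Lagrangian fibration of a compact hyperk\"ahler manifold, over any Stein open subset of the base. Examples are the Beauville--Mukai systems \cite{DM} and the intermediate Jacobian fibrations of \cite{LSV}. We also determine exactly which twists of $\cA$ by a class in $\hbar H^2(X,\C)[[\hbar]]$ remain integrable (Theorem~\ref{thm:twist}). Further consequences concern singular symplectic varieties, real phase spaces and commuting differential operators.

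We settle the question only for systems whose complex fibres are compact, and for their open subsets and real forms. For an arbitrary polynomial system on $\C^{2n}$ it remains open. Unlike \cite{BD}, we do not identify the spectrum of the quantum Hamiltonians. The principle of killing anomalies by torsion-freeness is that of \cite{GvS}, and Koll\'ar's theorem was applied to Lagrangian fibrations by Matsushita \cite{Ma}. The construction of Section~\ref{sec:curved} is that of Cattaneo, Felder and Tomassini \cite{CFT}; see \cite{CDH,K2} for complex manifolds and varieties.

The paper is organized as follows. Section~\ref{sec:prelim} recalls formality, curved algebras and integrable systems. Section~\ref{sec:curved} attaches a curved algebra to a holomorphic Poisson manifold. Section~\ref{sec:adapted} proves Main Theorem~\ref{mt1}. Section~\ref{sec:quantum} proves Main Theorem~\ref{mt2} and its consequences.

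\section{Preliminaries}\label{sec:prelim}

We work over $\C$. All commutators are graded.

\subsection{Kontsevich's formality}

Let $\cU$ be Kontsevich's $L_\infty$-morphism from the polyvector fields to the polydifferential operators on $\C[[y_1,\dots,y_d]]$. Its first Taylor coefficient is the Hochschild--Kostant--Rosenberg map. We normalize it so that a Poisson structure gives a product with $[a,b]=\hbar\{a,b\}+O(\hbar^2)$. We use three of its properties \cite[Sections 6 and 7]{K1}.
\begin{description}[itemsep=1pt]
\item[(K1)] Each $\cU_n$ is a sum of contractions of partial derivatives of its arguments. In particular it is $\mathrm{GL}_d(\C)$-equivariant.
\item[(K2)] For $n\ge2$, $\cU_n$ vanishes if all arguments are vector fields.
\item[(K3)] For $n\ge2$, $\cU_n$ vanishes if one argument is a linear vector field.
\end{description}
In the language of \cite{ENST}, (K3) says that $\cU$ is $\mathfrak{gl}_d$-adapted.

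\subsection{Curved algebras}

\begin{definition}[Curved algebra]
A curved algebra $(E,D,R)$ consists of
\begin{enumerate}
\item a non-negatively graded associative unital $\C[[\hbar]]$-algebra $E$, which in each degree is $\hbar$-adically complete and without $\hbar$-torsion;
\item a derivation $D$ of degree one and an element $R\in\hbar E^2$, with $D^2=[R,\cdot\,]$ and $DR=0$.
\end{enumerate}
A morphism is a morphism of graded algebras that preserves $D$ and $R$.
\end{definition}

A bar denotes reduction modulo $\hbar$. Thus $(\bar E,\bar D)$ is a cochain complex. For $\gamma\in\hbar E^1$ put
\begin{equation}
D_\gamma=D+[\gamma,\cdot\,],\qquad R_\gamma=R+D\gamma+\gamma^2 .
\end{equation}
Then $(E,D_\gamma,R_\gamma)$ is again a curved algebra, the \emph{twist} by $\gamma$. We call $\gamma$ \emph{flat} if $R_\gamma=0$.

An element $u\in1+\hbar E^0$ acts by the gauge transformation $\gamma\mapsto u\gamma u^{-1}+uD(u^{-1})$. This conjugates $D_\gamma$ and $R_\gamma$ by $u$. For $u=1+\hbar^kw$ it changes $\gamma$ by $-\hbar^kDw$ modulo $\hbar^{k+1}$.

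\begin{definition}[Tame curved algebra]\label{def:tame}
A curved algebra is tame if there are a flat element $\gamma_0$ and a closed graded commutative $\C[[\hbar]]$-subalgebra $C\subseteq\ker D_{\gamma_0}$ such that $C\to H^\bullet(\bar E)$ is surjective.
\end{definition}

Tameness is preserved by isomorphisms and twists. After twisting we may always assume $\gamma_0=0$.

\begin{lemma}\label{lem:tame}
Let $E$ be tame with $\gamma_0=0$, and let $1\le n\le\infty$, where $\hbar^\infty=0$.
\begin{enumerate}
\item If $R_\gamma\equiv0 \bmod\hbar^n$, then $\gamma$ is gauge equivalent to $c+\hbar^n\beta$ with $c\in\hbar C^1$ and $\beta\in E^1$.
\item Let $c\in\hbar C^1$. If $D_cz\equiv0\bmod\hbar^n$, then $z=z_0+D_cw+\hbar^nz'$ with $z_0\in C$ and $w,z'\in E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $C$ is graded commutative and $DC=0$, every $c\in\hbar C^1$ is flat and satisfies $D_cC=0$.

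For \textit{i.)}, suppose $\gamma=c+\hbar^k\beta$ with $k<n$. We can start with $k=1$ and $c=0$. Then $R_\gamma\equiv\hbar^kD\beta$ modulo $\hbar^{k+1}$, so $\bar\beta$ is a cocycle. Write $\beta\equiv c'+Dw\bmod\hbar$ with $c'\in C^1$. The gauge transformation by $1+\hbar^kw$ makes $\gamma$ congruent to $c+\hbar^kc'$ modulo $\hbar^{k+1}$.

For \textit{ii.)}, suppose $z=z_0+D_cw+\hbar^kz'$ with $0\le k<n$. Then $D_cz=\hbar^kD_cz'$, so $\bar z'$ is a cocycle. Modulo $\hbar$ it is an element of $C$ plus a coboundary, and this raises $k$ by one.

For $n=\infty$ both inductions converge $\hbar$-adically.
\end{proof}

\subsection{Integrable systems}

\begin{definition}[Compact integrable system]\label{def:cis}
Let $(X,\pi)$ be a connected holomorphic Poisson manifold. A compact integrable system is a proper surjective holomorphic map $f\colon X\to B$ with connected fibres onto a normal Stein space, such that
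\begin{enumerate}
\item the elements of $\cO(X)=\cO(B)$, called Hamiltonians, Poisson commute;
\item the general fibre is a complex torus, whose tangent spaces are spanned by the vector fields of the Hamiltonians.
\end{enumerate}
The system is algebraic if $X$ is quasi-projective, $\pi$ is algebraic, $B$ is affine and $f$ is projective. The Hamiltonians are then the regular functions.
\end{definition}

For example, let $X$ be symplectic of dimension $2n$. Let $X\to\C^n$ be a proper map whose components commute and are generically independent. By Liouville's theorem its Stein factorization is a compact integrable system.

A \emph{quantization} of $X$ is a sheaf $\cA$ of $\C[[\hbar]]$-algebras with a morphism $\cA\to\cO_X$, which is locally $\cO_X[[\hbar]]$ with a star product for $\pi$. Star products are given by holomorphic bidifferential operators, or by regular ones in the algebraic case.

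We need the following result on singular fibres.

\begin{theorem}[{\cite[Theorem 2.1]{Ko}, \cite{Ta}}]\label{thm:tf}
Let $f\colon X\to B$ be a proper surjective map from a connected K\"ahler manifold to a reduced irreducible complex space. Alternatively, let $f$ be a projective surjective morphism from a smooth quasi-projective variety to a variety. Then all the sheaves $R^if_*K_X$ are torsion-free.
\end{theorem}

\section{The curved algebra of a Poisson manifold}\label{sec:curved}

Let $(X,\pi)$ be a holomorphic Poisson manifold of dimension $d$. Let $J\to X$ be the bundle of formal holomorphic functions, with fibres $\hat\cO_{X,x}$, and let $\mathfrak m\subset J$ be the bundle of maximal ideals. The bundle $J$ has a canonical flat connection $\bar D$. Its flat sections are the Taylor expansions $\tau(g)$ of holomorphic functions $g$.

Let $s\colon S\to X$ be a smooth fibre bundle with contractible fibres. The main case is $S=X$. By the formal Poincar\'e lemma, the Dolbeault lemma and homotopy invariance, the smooth forms with values in $s^*J$ satisfy
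\begin{equation}\label{eq:res}
H^\bullet\bigl(\Omega(S,s^*J),\bar D\bigr)=H^\bullet(X,\cO_X).
\end{equation}
The same holds for the jets of any holomorphic vector bundle. The inclusion of scalar forms induces the natural map $H^\bullet(X,\C)\to H^\bullet(X,\cO_X)$.

\begin{definition}[Chart field]
A chart field on $S$ is a smooth splitting of $s^*\mathfrak m\to s^*T^*X$, where $T^*X=\mathfrak m/\mathfrak m^2$.
\end{definition}

Chart fields exist and form a convex set. A chart field and a local frame of $s^*TX$ identify the fibres of $s^*J$ with $\C[[y_1,\dots,y_d]]$. Then $\bar D=\dd+A$, where $A$ is a one-form with values in formal vector fields. The Taylor expansion $\tau\pi$ is a flat family of formal Poisson structures. For $k=0,1,2$ put
\begin{equation}\label{eq:Pi}
\Pi_k=\sum_{n\ge1}\frac{\hbar^n}{k!\,n!}\;
\cU_{k+n}(\underbrace{A,\dots,A}_{k},\underbrace{\tau\pi,\dots,\tau\pi}_{n}).
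\end{equation}
This is a $k$-form with values in operators with $2-k$ arguments.

\begin{proposition}[\cite{CFT}]\label{prop:CFT}
The space $E(S)=\Omega(S,s^*J)[[\hbar]]$ is a curved algebra with
\[
a\star b=ab+\Pi_0(a,b),\qquad D=\bar D+\Pi_1,\qquad R=\pm\Pi_2 ,
\]
where the sign is fixed by the conventions for $\cU$. Scalar forms are central, and $D$ acts on them as $\dd$. The construction commutes with pull-back of chart fields.
\end{proposition}

\begin{proof}
In a local frame, $A+\hbar\tau\pi$ is a Maurer--Cartan element in the forms with values in polyvector fields. By (K2) its image under $\cU$ is $A+\Pi_0+\Pi_1+\Pi_2$. Terms with three or more copies of $A$ vanish for degree reasons.

The components of the Maurer--Cartan equation in form degrees $0,1,2,3$ say that $\star$ is associative, that $D$ is a derivation, that $D^2=[R,\cdot\,]$ and that $DR=0$. Under a change of frame, $A$ transforms tensorially up to a linear vector field. By (K1) and (K3) the $\Pi_k$ are therefore globally defined.
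\end{proof}

\begin{lemma}\label{lem:indep}
The curved algebras of two chart fields on $S$ are isomorphic up to a twist. The isomorphism fixes scalar forms, and modulo $\hbar$ it is the identity of $\Omega(S,s^*J)$.
\end{lemma}

\begin{proof}
Join the chart fields linearly, which gives a chart field on $S\times[0,1]$. With $t$ the coordinate on $[0,1]$, write
\[
D=D_t+\dd t\,(\partial_t+L_t),\qquad R=R_t+\dd t\wedge\rho_t .
\]
Modulo $\hbar$, the operator $L_t$ is a formal vector field vanishing to second order, and $\partial_t+L_t$ is the trivial connection of $s^*J$ along $[0,1]$. Hence parallel transport for $\partial_t+L_t$ exists, order by order in $\hbar$. It identifies the products $\star_t$, because $D$ is a derivation.

In this trivialization the $\dd t$-components of $D^2=[R,\cdot\,]$ and $DR=0$ read
\[
\partial_tD_t=[\rho_t,\cdot\,],\qquad \partial_tR_t=D_t\rho_t .
\]
Put $\gamma_t=\int_0^t\rho_{t'}\,\dd t'$, which is divisible by $\hbar$. The first equation gives $D_t=(D_0)_{\gamma_t}$. Then $\partial_t(R_0)_{\gamma_t}=D_t\rho_t$, so the second gives $R_t=(R_0)_{\gamma_t}$.
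\end{proof}

\begin{lemma}\label{lem:sheaf}
Let $\gamma\in\hbar E^1(X)$ be flat. The sheaf $\cA$ of $D_\gamma$-closed sections of degree zero is a quantization of $X$, and
\[
H^\bullet(X,\cA)=H^\bullet(E(X),D_\gamma).
\]
Over every Stein open subset $V$, the sheaf $\cA$ is $\cO_V[[\hbar]]$ with a star product.
\end{lemma}

\begin{proof}
We conjugate $D_\gamma$ into $\bar D$ over $V$, one order at a time. Suppose that $D_\gamma=\bar D+\hbar^kP+O(\hbar^{k+1})$. Here $P$ is a one-form with values in fibrewise differential operators of bounded order that vanish on constants. Such operators are the jets of a holomorphic vector bundle, whose first cohomology on $V$ is zero. From $D_\gamma^2=0$ we get $[\bar D,P]=0$. So $P=[\bar D,G]$, and conjugation by $1+\hbar^kG$ removes $P$.

In the limit $D_\gamma$ becomes $\bar D$, and the closed sections become $\tau(\cO_V)[[\hbar]]$. Since $\bar D$ is a derivation of the conjugated product, the coefficients of that product are flat. They are therefore holomorphic bidifferential operators. The commutator is unchanged modulo $\hbar^2$. The same conjugation shows that the sheaves $E^\bullet$ form a fine resolution of $\cA$.
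\end{proof}

\begin{remark}[The algebraic case]\label{rem:alg}
Let $X$ be a smooth quasi-projective Poisson variety. By Jouanolou \cite{Jo} there is a torsor $s\colon S\to X$ under a vector bundle with $S$ affine. Algebraic chart fields exist on $S$, since algebraic vector bundles on $S$ are projective. Using algebraic forms on $S$, formula \eqref{eq:Pi} defines a curved algebra $E_{\rm alg}(X)$.

The relative de Rham complex of $s$ is a resolution of $\cO_X$. So \eqref{eq:res} holds with Zariski cohomology, over every open subset of $X$. Lemma~\ref{lem:sheaf} then holds with the same proof, with affine in place of Stein and with $\cA(V)$ the closed sections over $s^{-1}(V)$. Regarding algebraic forms as smooth forms gives a morphism $E_{\rm alg}(X)\to E(S)$.
\end{remark}

\section{An adapted formality near a Liouville torus}\label{sec:adapted}

In this section $f\colon X_U\to U$ is a proper holomorphic submersion onto a small ball, whose fibres are complex tori of dimension $r$. We assume that $X_U$ has a holomorphic Poisson structure $\pi$ for which the functions in $\cO(U)$ commute. We call this a \emph{torus family}. A compact integrable system restricts to a torus family over every small ball around a general point of $B$.

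Let $b$ be coordinates on $U$. Exponentiating a frame of vertical vector fields along a section gives
\begin{equation}
X_U=(U\times\C^r)\big/\bigl\{(b,\theta)\sim(b,\theta+\lambda_j(b))\bigr\},
\end{equation}
with holomorphic periods $\lambda_1,\dots,\lambda_{2r}\colon U\to\C^r$. Writing $\theta=\sum_jt_j\lambda_j(b)$ with $t_j$ real identifies $X_U$ smoothly with $U\times(\mathbb R/\mathbb Z)^{2r}$.

\begin{definition}[Adapted chart field]\label{def:adapted}
A chart field on $X_U$ is adapted to the Hamiltonians if
\[
\Pi_0(\tau h,\tau h')=0,\qquad \Pi_1(\tau h)=0,\qquad \Pi_2=0
\qquad\text{for all }h,h'\in\cO(U).
\]
\end{definition}

This resembles the condition of \cite{ENST}. It says that the higher Taylor coefficients of $\cU$ create no curvature, and that the classical momentum map is already a quantum momentum map.

\begin{lemma}\label{lem:pi}
On $U\times\C^r$ we have $\{b_i,b_j\}=0$. The brackets $\{b_i,\theta_k\}$ are independent of $\theta$, and the brackets $\{\theta_k,\theta_l\}$ are affine in $\theta$.
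\end{lemma}

\begin{proof}
The first claim is the assumption. The deck transformations $\theta\mapsto\theta+\lambda_j(b)$ are Poisson maps, and $\{b_i,\lambda_j(b)\}=0$. So $\{b_i,\theta_k\}$ is holomorphic and periodic in $\theta$, hence a function of $b$.

It follows that a deck transformation changes $\{\theta_k,\theta_l\}$ by a function of $b$. The $\theta$-derivatives of this bracket are therefore periodic, hence independent of $\theta$.
\end{proof}

The next theorem is the precise form of Main Theorem~\ref{mt1}.

\begin{theorem}\label{thm:adapted}
Every torus family has a chart field adapted to the Hamiltonians.
\end{theorem}

\begin{proof}
At the point $(b,t)$ we use the holomorphic chart
\begin{equation}\label{eq:chart}
(y,\eta)\longmapsto\Bigl(b+y,\ \eta+\sum_jt_j\lambda_j(b+y)\Bigr).
\end{equation}
Adding an integer to $t_j$ changes it by a deck transformation. So \eqref{eq:chart} defines a chart field on $X_U$, together with a global frame. Differentiating \eqref{eq:chart} with respect to $b$ and $t$ gives
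\begin{equation}\label{eq:A}
A=-\sum_i\dd b_i\,\partial_{y_i}-\sum_{j,k}\dd t_j\,\lambda_j^k(b+y)\,\partial_{\eta_k}.
\end{equation}

Give $\eta_k$ weight $1$ and $\partial_{\eta_k}$ weight $-1$. Give $y_i$ and $\partial_{y_i}$ weight $0$. The data in \eqref{eq:Pi} have the following weights.
\begin{enumerate}
\item For $h\in\cO(U)$, the series $\tau h=h(b+y)$ has weight $0$.
\item By \eqref{eq:A}, the components of $A$ have weights $0$ and $-1$.
\item The components of $\tau\pi$ have weights $-1$ and $-2$. Indeed, $\eta$ differs from $\theta$ by a function of $y$. So Lemma~\ref{lem:pi} gives $\{y_i,y_j\}=0$, with $\{y_i,\eta_k\}$ independent of $\eta$ and $\{\eta_k,\eta_l\}$ affine in $\eta$.
\end{enumerate}
By (K1), $\cU$ commutes with the scaling of $\eta$, so weights add. Every term of \eqref{eq:Pi} contains $\tau\pi$ at least once. Hence $\Pi_0(\tau h,\tau h')$, $\Pi_1(\tau h)$ and $\Pi_2$ take values in formal functions of strictly negative weight. Such functions are zero.
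\end{proof}

\begin{corollary}\label{cor:tame}
Let $S\to X_U$ be a fibre bundle with contractible fibres, with any chart field. Then $E(S)$ is tame.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:indep} we may use the pull-back of the adapted chart field. Then $R=0$, and we take $\gamma_0=0$ and
\begin{equation}\label{eq:C}
C=\bigl(\tau(\cO(U))\otimes\Lambda(\dd t_1,\dots,\dd t_{2r})\bigr)[[\hbar]].
\end{equation}
By Definition~\ref{def:adapted}, $C$ is a graded commutative subalgebra killed by $D$.

For a complex torus $T$, the map $H^i(T,\C)\to H^i(T,\cO_T)$ is surjective. The sheaves $R^if_*\cO_{X_U}$ are locally free and commute with base change, because the dimensions of these groups are constant. So they are generated by the classes of the forms in $\Lambda^i(\dd t_1,\dots,\dd t_{2r})$. Since $U$ is Stein, $C$ maps onto $H^\bullet(X_U,\cO)$.
\end{proof}

\section{Quantum integrability}\label{sec:quantum}

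\subsection{From one fibre to all fibres}

\begin{proposition}\label{prop:prop}
Let $\rho\colon E\to E'$ be a morphism of curved algebras with $E'$ tame. Assume that $H^i(\bar E)\to H^i(\bar E')$ is injective for $i\le2$.
\begin{enumerate}
\item $E$ has a flat element.
\item For every flat $\gamma$, the algebra $H^0(E,D_\gamma)$ is commutative and maps onto $H^0(\bar E)$.
\item Assume injectivity in all degrees. Then $H^\bullet(E,D_\gamma)$ is graded commutative and has no $\hbar$-torsion, and its reduction is $H^\bullet(\bar E)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We twist $E'$ by its element $\gamma_0$, and write $\gamma'=\rho(\gamma)-\gamma_0$ for $\gamma\in\hbar E^1$. Lemma~\ref{lem:tame} then applies to $\gamma'$, and $R_{\gamma'}=\rho(R_\gamma)$.

\textit{i.)} Suppose $R_\gamma=\hbar^nq$. For $n=1$ we can take $\gamma=0$. Since $D_\gamma R_\gamma=0$, the element $\bar q$ is a cocycle. By Lemma~\ref{lem:tame}, $\gamma'$ is gauge equivalent to $c+\hbar^n\beta$. The curvature of the latter is $\hbar^nD\beta$ modulo $\hbar^{n+1}$, and conjugation does not change this leading term. So $\rho(\bar q)$ is exact.

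By injectivity, $\bar q=\bar D\bar v$ for some $v\in E^1$. Replacing $\gamma$ by $\gamma-\hbar^nv$ raises $n$ by one. The limit is flat.

\textit{ii.)} and \textit{iii.)} Let $\gamma$ be flat. After a gauge transformation of $E'$ we may assume $\gamma'=c\in\hbar C^1$. By Lemma~\ref{lem:tame} with $n=\infty$, every class in $H^\bullet(E',D_c)$ has a representative in $C$. So this algebra is graded commutative. It maps onto $H^\bullet(\bar E')$, and the long exact sequence of multiplication by $\hbar$ shows that it has no $\hbar$-torsion.

We next lift classes. Let $z\in E^i$ satisfy $D_\gamma z=\hbar^nq$ with $n\ge1$. By Lemma~\ref{lem:tame} we have $\rho(z)=z_0+D_cw+\hbar^nz'$, so $\rho(q)=D_cz'$. Injectivity in degree $i+1$ shows that $\bar q$ is exact. Hence $z$ can be corrected at order $\hbar^n$ so as to raise $n$. In the limit, every class in $H^i(\bar E)$ lifts to $H^i(E,D_\gamma)$. If this holds for all $i$, the long exact sequence gives the claims on torsion and reduction.

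Finally, $H^i(E,D_\gamma)\to H^i(E',D_c)$ is injective whenever its analogue modulo $\hbar$ is. Indeed, let $z$ be a cocycle with $\rho(z)$ exact. Then $\bar z$ is exact, so $z=D_\gamma w_0+\hbar z_1$ with $z_1$ a cocycle. As $H^i(E',D_c)$ has no $\hbar$-torsion, $\rho(z_1)$ is exact. Iterating gives $z=D_\gamma(w_0+\hbar w_1+\cdots)$. Commutativity is therefore inherited from $E'$.
\end{proof}

\begin{theorem}\label{thm:general}
Let $X$ be a connected holomorphic Poisson manifold, or a smooth quasi-projective Poisson variety. Suppose that an analytic open subset $X_U\subseteq X$ is a torus family, and that
\begin{equation}\label{eq:inj}
H^i(X,\cO_X)\longrightarrow H^i(X_U,\cO)
\end{equation}
is injective for $i=1,2$. Then $X$ has a quantization $\cA$ such that $\cA(X)$ is commutative and $\cA(X)\to\cO(X)$ is surjective.

If \eqref{eq:inj} is injective for all $i$, then $H^\bullet(X,\cA)$ is graded commutative and has no $\hbar$-torsion, and its reduction is $H^\bullet(X,\cO_X)$.
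\end{theorem}

\begin{proof}
For $i=0$ the map \eqref{eq:inj} is injective because $X$ is connected. In the holomorphic case we apply Proposition~\ref{prop:prop} to the restriction $E(X)\to E(X_U)$. In the algebraic case we apply it to $E_{\rm alg}(X)\to E(s^{-1}(X_U))$, with $s$ as in Remark~\ref{rem:alg}.

In both cases the target is tame by Corollary~\ref{cor:tame}, and the map on cohomology modulo $\hbar$ is \eqref{eq:inj}. Lemma~\ref{lem:sheaf} turns a flat element into the required sheaf.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{mt2}]
Write $K_X=f^*L$. By the projection formula and Theorem~\ref{thm:tf}, the sheaves
\[
R^if_*\cO_X=R^if_*K_X\otimes L^{-1}
\]
are torsion-free. Let $U$ be a small ball around a general point of $B$, and put $X_U=f^{-1}(U)$.

Since $B$ is Stein or affine, and $U$ is Stein, \eqref{eq:inj} is the restriction of sections of $R^if_*\cO_X$ from $B$ to $U$. In the algebraic case this uses GAGA for the projective morphism $f$. As $B$ is irreducible, a section that vanishes on $U$ is supported on a nowhere dense analytic subset. It is thus a torsion section, and so it is zero. Hence \eqref{eq:inj} is injective for all $i$, and Theorem~\ref{thm:general} applies.
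\end{proof}

\subsection{Which quantizations are integrable}

Let $\kappa\in\hbar\,\Omega^2(X)[[\hbar]]$ be a closed scalar two-form. It is central and killed by $D$, so $(E(X),D,R+\kappa)$ is a curved algebra. This modification is the analogue of changing the characteristic class in Fedosov's construction. Lemma~\ref{lem:sheaf} applies to it without change.

We call $\kappa$ \emph{integrable} if this curved algebra has a flat element whose quantization $\cA$ satisfies part \textit{i.)} of Main Theorem~\ref{mt2}.

\begin{theorem}\label{thm:twist}
Under the assumptions of Main Theorem~\ref{mt2}, $\kappa$ is integrable if and only if its class vanishes in $H^2(T,\C)[[\hbar]]$ for a general fibre $T$.
\end{theorem}

\begin{proof}
The inclusion of $T$ in $X_U$ is a homotopy equivalence. If the class vanishes on $T$, then $\kappa$ is exact on $X_U$. Twisting by a scalar primitive removes $\kappa$ and does not change $D$. So the curved algebra is still tame over $X_U$, and the proof of Main Theorem~\ref{mt2} applies.

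Conversely, let $\kappa$ be integrable, and suppose that its class on $T$ is not zero. Restrict to $X_U$ and pass to the adapted chart field by Lemma~\ref{lem:indep}. Absorbing an exact scalar form into the flat element $\gamma$, we may assume that
\[
R_\gamma=-\kappa,\qquad \kappa=\hbar^k\kappa_0+O(\hbar^{k+1}),\qquad 0\ne[\kappa_0]\in H^2(T,\C).
\]
By Lemma~\ref{lem:tame} we may also assume $\gamma=c+\hbar^k\beta$ with $c\in\hbar C^1$. Then
\begin{equation}\label{eq:t1}
\bar D\bar\beta=-\kappa_0,\qquad D_\gamma\equiv D_c+\hbar^{k+1}\{\bar\beta,\cdot\,\}\bmod\hbar^{k+2}.
\end{equation}

After shrinking $U$, there are Hamiltonians $h_1,\dots,h_r$ whose vector fields form a frame of the vertical bundle. Put $\xi_i=\{\tau h_i,\cdot\,\}$. Let $\hat h_i$ be commuting $D_\gamma$-closed lifts of the $h_i$. They are $D_c$-closed modulo $\hbar^{k+1}$. So Lemma~\ref{lem:tame} gives $\hat h_i=c_i+\hbar^{k+1}w_i$ with $c_i\in C^0$ and $\bar c_i=\tau h_i$. The leading terms of $D_\gamma\hat h_i=0$ and $[\hat h_i,\hat h_j]=0$ are
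\begin{equation}\label{eq:t2}
\bar D\bar w_i=\xi_i\bar\beta,\qquad \xi_i\bar w_j=\xi_j\bar w_i .
\end{equation}

Consider the Chevalley--Eilenberg complex of the commuting operators $\xi_i$, with coefficients in $(\Omega(X_U,J),\bar D)$. By \eqref{eq:t1} and \eqref{eq:t2}, the form $\kappa_0$ is a coboundary in its total complex. This total complex is a fine resolution of the holomorphic relative de Rham complex of $f$, hence of $f^{-1}\cO_U$. So $\kappa_0$ vanishes in $H^2(X_U,f^{-1}\cO_U)$. Restricting to $T$ and evaluating functions at the point $f(T)$ gives $[\kappa_0]=0$ in $H^2(T,\C)$, a contradiction.
\end{proof}

\subsection{Consequences}

We first return to star products. Open subsets of a compact system may contain arbitrary points of its singular fibres.

\begin{corollary}\label{cor:star}
Assume the hypotheses of Main Theorem~\ref{mt2}, and let $H_1,\dots,H_m$ be Hamiltonians. There are pairwise commuting corrections $\hat H_i=H_i+O(\hbar)$
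\begin{enumerate}
\item for a holomorphic star product on any Stein open subset of $X$;
\item for the Moyal product in a Darboux chart around any point, if $X$ is symplectic;
\item for a star product on $C^\infty(M,\C)[[\hbar]]$, if $M\subset X$ is a real-analytic Poisson manifold whose complexification is a neighbourhood of $M$ in $X$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first claim follows by restriction and Lemma~\ref{lem:sheaf}. For the second, recall that on a Darboux ball every holomorphic star product is equivalent to the Moyal product.

For the third, $M$ has a Stein neighbourhood in $X$ by Grauert's theorem. Holomorphic bidifferential operators restrict to $M$. The identities between them hold on smooth functions, because they hold on analytic ones.
\end{proof}

The total space may also be singular. Symplectic singularities are understood in the sense of Beauville \cite{Be}.

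\begin{corollary}\label{cor:sing}
Let $X$ be a quasi-projective variety with symplectic singularities. Let $f\colon X\to B$ be a projective surjective morphism to an affine variety. Assume that its general fibre is a Lagrangian abelian variety contained in the smooth locus $X_{\rm reg}$. Then $X_{\rm reg}$ has an algebraic quantization in which all regular functions on $B$ have commuting lifts.
\end{corollary}

\begin{proof}
By \cite[Corollary 1.4.3]{BCHM} there is a projective crepant morphism $X'\to X$ with $X'$ terminal. It is an isomorphism over $X_{\rm reg}$. The variety $X'$ again has symplectic singularities, and by \cite{Na} its singular locus has codimension at least four. Since $X'$ is Cohen--Macaulay,
\[
H^i(X'_{\rm reg},\cO)=H^i(X',\cO)\qquad\text{for }i\le2 .
\]

Let $f'\colon X'\to B$ be the induced map, and let $\tilde f\colon\tilde X\to B$ be its composition with a resolution of $X'$. The singularities of $X'$ are rational and $K_{X'}$ is trivial. Hence $R^if'_*\cO_{X'}=R^i\tilde f_*K_{\tilde X}$, which is torsion-free by Theorem~\ref{thm:tf}.

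Over a general small ball $U$ we get a torus family $X_U\subset X'_{\rm reg}$. As in the proof of Main Theorem~\ref{mt2}, the map \eqref{eq:inj} for $X'_{\rm reg}$ is injective for $i\le2$. We apply Theorem~\ref{thm:general} to $X'_{\rm reg}$ and restrict to $X_{\rm reg}$.
\end{proof}

In the presence of a scaling symmetry the formal parameter can be removed. A \emph{sheaf of twisted differential operators} on a complex manifold $N$ is a filtered sheaf of algebras whose associated graded Poisson algebra is identified with $\mathrm S(TN)$.

\begin{corollary}\label{cor:tdo}
Assume the hypotheses of Main Theorem~\ref{mt2}. Suppose that $X$ contains $T^*N$ as an open Poisson submanifold, and that the rotation of the cotangent fibres extends to a holomorphic circle action on $X$. Then there is a sheaf of twisted differential operators on $N$ with commuting global sections whose symbols are the homogeneous Hamiltonians.
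\end{corollary}

\begin{proof}
Give $\hbar$ weight one, so that $\hbar\pi$ is invariant. By averaging we find an invariant chart field, and then the circle acts on the curved algebra $E(X)$. In the proof of Proposition~\ref{prop:prop} we project each chosen primitive to the appropriate weight. This gives an invariant flat element, and homogeneous lifts of the homogeneous Hamiltonians.

For $V\subseteq N$ open, let $\cA_k(V)$ be the space of elements of weight $k$ in $\cA(T^*V)$. If $V$ is Stein, so is $T^*V$, and $\cA(T^*V)\to\cO(T^*V)$ is surjective. Projecting to weight $k$ gives
\[
\cA_k/\hbar\cA_{k-1}=\mathrm S^k(TN).
\]
Moreover $\cA_k=0$ for $k<0$, because $T^*V$ has no nonzero functions of negative weight. Thus $\bigl(\bigoplus_k\cA_k\bigr)/(\hbar-1)$ is a sheaf of twisted differential operators. The images of the homogeneous lifts commute and have the required symbols.
\end{proof}

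Take for $N$ a moduli space of stable bundles of coprime rank and degree on a curve. The corollary then gives commuting quantum Hitchin Hamiltonians, known from \cite{BD}, without any use of affine Lie algebras.

\section*{Outlook}

We mention two directions for further work.

The first concerns systems with non-compact fibres. Compactness entered in two places. It produced the torus family on which the formality is adapted, and it gave torsion-freeness. Without it the obstruction groups may have elements supported on singular fibres, and we do not know whether an anomaly can be such an element.

The second concerns the spectrum of the commutative algebra $\cA(X)$. For the Hitchin system the analogous spectrum is a space of opers \cite{BD}. It would be interesting to have a geometric description for an arbitrary compact integrable system.

\end{document}
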